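\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mean}{mean}

\title{Boundary Conditions for Symmetric Hyperbolic Systems with Characteristics of Arbitrary Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-characteristic initial-boundary-value problems for symmetric hyperbolic systems with variable coefficients, with no hypothesis on the multiplicities of the characteristics. In this generality the uniform Kreiss condition is known to be insufficient. We introduce a complete Kreiss condition, which at each real frequency is a linear matrix inequality. We prove that it is necessary and sufficient for strong well-posedness that persists under small perturbations of the coefficients. Necessity comes from an instability caused by stiff source terms, and sufficiency from the energy identity and the Laplace transform. As an application, we construct smooth Kreiss symmetrizers at glancing points of variable multiplicity, including those of three-dimensional elasticity. We also give an ill-posed problem whose frozen coefficients stay in an open set on which the uniform Kreiss condition holds.
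\end{abstract}

\noindent\textbf{Keywords:} symmetric hyperbolic systems, boundary conditions, variable multiplicities, Kreiss symmetrizer, energy estimate, Laplace transform

\medskip
\noindent\textbf{AMS subject classification:} 35L50, 35L40, 15A63

\section{Introduction}

The subject of this paper is the choice of boundary conditions for symmetric hyperbolic systems
\begin{equation}\label{sys}
\cL U:=A_0U_t+A_1U_x+\sum_{j=2}^dA_jU_{y_j}=F\quad(x>0),\qquad BU|_{x=0}=b .
\end{equation}
Here $y=(y_2,\dots,y_d)$, the unknown $U$ has $n$ components, and the real symmetric matrices $A_j$ depend on $(t,x,y)$. The matrix $A_0$ is positive definite and $A_1$ is invertible. Such problems arise in gas dynamics, in magnetohydrodynamics and in the linearization of shock fronts. Their boundary conditions are often not dissipative.

The basic question is how to decide well-posedness from the frozen coefficients. For strictly hyperbolic problems the answer is the uniform Kreiss condition (UKC) \cite{Kr,Sa}. It remains the answer under the block structure condition \cite{MO}, and hence for constant multiplicities \cite{Me1}.

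Much less is known when the multiplicities vary. M\'etivier and Zumbrun \cite{MZ} constructed smooth symmetrizers when every multiple characteristic is geometrically regular or totally nonglancing. For certain other nonglancing crossings, they characterized the existence of a smooth symmetrizer by the dissipativity of a reduced problem. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} proved that the UKC suffices for all symmetric systems with \emph{constant} coefficients, and noted that their argument has no obvious extension to variable ones. M\'etivier \cite{Me3} proved $L^2$ well-posedness under the UKC for a wide class of systems. He also showed by an example that the UKC does not suffice for all symmetric systems with variable coefficients. The lack of a general theory matters in applications. Coulombel and Williams \cite[\S6.3]{CW} point out that elasticity in dimension $d\ge3$ has glancing characteristics of variable multiplicity to which the known symmetrizers do not apply.

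Our aim is to find the condition that replaces the UKC. Since the coefficients of a quasilinear problem are not known in advance, we ask the question in the following form: \emph{for which constant coefficients are all nearby variable-coefficient problems \eqref{sys} strongly well-posed?} We obtain three results.
\begin{enumerate}
\item[(I)] This happens if and only if an algebraic condition holds, which we call the complete Kreiss condition (CKC). No assumption is made on multiplicities, on regularity of eigenvalues, or on glancing (Theorem \ref{main}).
\item[(II)] Under a sign condition on Jordan blocks, the CKC reduces to the UKC (Theorem \ref{signthm}). The same argument gives smooth symmetrizers at the glancing points discussed in \cite{CW} (Theorem \ref{elast}).
\item[(III)] In general the CKC is stronger than the UKC, even if the latter is imposed on all nearby constant-coefficient problems. In the gap there are smooth problems that admit no estimate with a finite loss of derivatives (Theorem \ref{example}).
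\end{enumerate}
The result closest to (I) is the criterion in \cite[\S6]{MZ}. It concerns the existence of symmetrizers under structural hypotheses, whereas (I) concerns well-posedness itself and needs no such hypotheses. Result (III) strengthens the negative result of \cite{Me3}, by allowing the UKC to hold on an open set of symmetric problems.

The method has a parallel in relaxation problems. Yong \cite{Y} and Zhou and Yong \cite{ZY} strengthen the Kreiss condition so that it holds uniformly in a large zero-order term. Otherwise solutions of the form $e^{\xi t/\epsilon}\hat U(x/\epsilon)$ may appear. In \cite{ZY} the strengthened condition is justified by using the energy identity in the interior and the Laplace transform for the boundary trace, with a decomposition taken from \cite{GKO}. System \eqref{sys} has no stiff term. However, a wave of very high frequency experiences a tiny perturbation of the $A_j$ as a large, energy-conserving source. The CKC is the condition that withstands all such sources.

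Our results are limited to non-characteristic boundaries. Moreover, (I) allows all symmetric perturbations. A particular family with extra structure, such as exactly decoupled modes, can be well-posed without the CKC, and the theorems of \cite{MZ,Me3} for such families are not contained in ours.

Several ingredients have precedents. Symmetrizers made of blockwise Friedrichs symmetrizers occur in \cite[Remark 6.12]{MZ}. Applying the energy identity to combinations of derivatives is the method of dissipative integrals of Blokhin and Trakhinin, see \cite{Tr}. The sign condition, and its relation to the uniqueness of invariant maximal semidefinite subspaces, are taken from Ran and Rodman \cite{RR}. In control theory, scalings give a conservative test for constant uncertainties \cite{Do} but an exact one for slowly varying uncertainties \cite{PT}. This analogy suggested (I) and (III). A related gap for real $6\times6$ matrices appears in \cite{CBA}.

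Section \ref{sec2} states the assumptions, introduces the CKC, and proves its necessity and its sufficiency. Section \ref{sec3} compares it with the UKC. Two lemmas are proved in the Appendix.

We close the introduction by recalling a canonical form \cite[Chapters 5 and 6]{GLR}. For a real monic polynomial $q$ of degree $m$, let $\mathcal V_q$ be the space of complex polynomials of degree less than $m$, with the Hermitian form
\[
[a,b]_q=\frac1{2\pi i}\oint\frac{a(z)\bar b(z)}{q(z)}\,dz .
\]
The contour is a large circle, and $\bar b$ has the conjugate coefficients of $b$. Multiplication by $z$ modulo $q$ is symmetric for this form. In the monomial basis, the form and this operator have real matrices that depend continuously on $q$.

Now let $A$ be invertible, with $A$ and $AG$ Hermitian. Then:
\begin{enumerate}
\item[(i)] The generalized eigenspaces of $G$ for $\kappa$ and $\kappa'$ are $A$-orthogonal unless $\kappa'=\bar\kappa$.
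\item[(ii)] For real $\kappa$, the generalized eigenspace is an $A$-orthogonal direct sum of \emph{blocks}. Each block can be identified with some $\mathcal V_{z^m}$, so that $G-\kappa$ is multiplication by $z$ and the form of $A$ is $\varepsilon[\cdot,\cdot]_{z^m}$ with $\varepsilon=\pm1$. The list of \emph{sizes} $m$ and \emph{signs} $\varepsilon$ is unique. If $A$ and $G$ are real, the identifications can be chosen real.
\end{enumerate}

\section{General Symmetric Problems}\label{sec2}

\subsection{Assumptions}

Let $\mathcal P$ be the set of tuples $p=(A_0,\dots,A_d,B)$ that satisfy
\begin{assumption}
The $A_j$ are real symmetric, $A_0>0$, and $A_1$ is invertible with $n^+$ positive eigenvalues. The matrix $B$ is a real $n^+\times n$ matrix of rank $n^+$.
\end{assumption}
Put $\Omega=\{(t,x,y):x>0\}$. A problem \eqref{sys} is given by a function $p:\bar\Omega\to\mathcal P$, whose component $B$ is used only at $x=0$. Solutions may be complex-valued. We write $\|\cdot\|$ and $\langle\cdot\rangle$ for the $L^2$ norms on $\Omega$ and on $\partial\Omega$. A subscript $\gamma$ means that the function is first multiplied by $e^{-\gamma t}$.

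The \emph{Kreiss estimate} states that, for some $C$ and $\gamma_0$,
\begin{equation}\label{KE}
\gamma\|U\|_\gamma^2+\langle U\rangle_\gamma^2\le C\big(\gamma^{-1}\|\cL U\|_\gamma^2+\langle BU\rangle_\gamma^2\big),
\qquad \gamma\ge\gamma_0,\quad U\in C_c^\infty(\bar\Omega).
\end{equation}
We call the problem \emph{strongly well-posed} if \eqref{KE} holds and, for every $T>0$ and all $L^2$ data $F$, $b$ and $U|_{t=0}=U_0$, there is a unique solution $U\in C([0,T];L^2)$, which satisfies
\begin{equation}\label{SG}
\max_{0\le t\le T}\|U(t)\|_{L^2}+\|U|_{x=0}\|_{L^2}\le C_T\big(\|U_0\|_{L^2}+\|F\|_{L^2}+\|b\|_{L^2}\big).
\end{equation}

For constant $p\in\mathcal P$, $\xi=\gamma+i\tau$ and $\omega\in\R^{d-1}$, the Laplace--Fourier transform of $\cL U=0$ is $\hat U_x=M\hat U$, where
\[
M=iG-\gamma A_1^{-1}A_0,\qquad G=-A_1^{-1}\Big(\tau A_0+\sum_{j=2}^d\omega_jA_j\Big).
\]
With $\re Y=(Y+Y^*)/2$, the energy identity takes the form
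\begin{equation}\label{energy}
\re(A_1M)=-\gamma A_0 .
\end{equation}
Let $E^S,E^C,E^U$ be the spectral subspaces of $M$ for the eigenvalues with negative, zero and positive real part. Let $\Pi^S,\Pi^C,\Pi^U$ be the associated projectors. If $\gamma>0$, then $\hat U^*A_1\hat U$ decreases strictly along nonzero solutions. Hence $E^C=0$, the matrix $A_1$ is positive definite on $E^S$ and negative definite on $E^U$, and $\dim E^S=n^+$. The UKC requires a constant $c>0$ such that
\[
|Bw|\ge c|w|\qquad\text{for all } w\in E^S(\xi,\omega),\quad \gamma>0 .
\]
By homogeneity, the frequencies may be restricted to
\[
\mathbb S=\{(\xi,\omega):\gamma\ge0,\ |\xi|^2+|\omega|^2=1\}.
\]

\subsection{Complete Kreiss Condition}

We first explain what to expect. Let $\tau^2+|\omega|^2=1$, let $H(t,x)$ be real symmetric, and consider
\begin{equation}\label{pert}
\cL_\lambda=\cL+\lambda^{-1}H(t,x)(\tau\partial_t+\omega\cdot\partial_y).
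\end{equation}
Its coefficients tend to those of $\cL$ as $\lambda\to\infty$. On a wave $e^{i\lambda(\tau t+\kappa x+\omega\cdot y)}$, however, the perturbation acts as the source term $iH$, which can be as large as we like. This source mixes the modes that share a real eigenvalue $\kappa$ of $G$. What survives the mixing is the time-averaged energy flux for each $\kappa$. This flux depends only on the average $X$ of $UU^*$ at the boundary, so we work with matrices $X$ in place of vectors.

Fix a frequency with $\gamma=0$, and let $\mathcal F$ be the cone of real polynomials that are positive on $\R$. A Hermitian matrix $X\ge0$ is called \emph{incoming} for $(A_1,G)$ if its range lies in $E^S\oplus E^C$ and
\[
\tr\big(A_1f(G)X\big)\ge0\qquad\text{for all } f\in\mathcal F.
\]
Let $\Pi_\kappa$ denote the spectral projector of $G$ for the eigenvalue $\kappa$.

\begin{lemma}\label{dual}
{\rm(a)} A matrix $X\ge0$ with range in $E^S\oplus E^C$ is incoming if and only if, for every real eigenvalue $\kappa$,
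\begin{equation}\label{moments}
\tr(A_1\Pi_\kappa X)\ge0,\qquad \tr\big(A_1(G-\kappa)^j\Pi_\kappa X\big)=0\quad(j\ge1).
\end{equation}
{\rm(b)} There is no nonzero incoming $X$ with $BX=0$ if and only if some $f\in\mathcal F$ satisfies
\begin{equation}\label{LMI}
w^*A_1f(G)w<0\qquad\text{for all nonzero } w\in\ker B\cap(E^S\oplus E^C).
\end{equation}
\end{lemma}

\begin{proof}
By property (i), $E^S$ is $A_1$-orthogonal to $E^S\oplus E^C$. Therefore
\begin{equation}\label{taylor}
\tr\big(A_1f(G)X\big)=\sum_{\kappa\ \mathrm{real}}\ \sum_{j<n}\frac{f^{(j)}(\kappa)}{j!}\tr\big(A_1(G-\kappa)^j\Pi_\kappa X\big).
\end{equation}
The only constraint on these real Taylor coefficients is $f(\kappa)>0$. Indeed, Hermite interpolation of local square roots gives a real polynomial $g$ such that $g^2$ has the prescribed coefficients. Then $g^2+\prod_\kappa(z-\kappa)^{2n}$ has the same coefficients and belongs to $\mathcal F$. This proves (a).

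For (b), let $V=\ker B\cap(E^S\oplus E^C)$. We may assume $V\ne0$. If \eqref{LMI} holds, then $\tr(A_1f(G)X)<0$ for every nonzero $X\ge0$ with range in $V$. If it holds for no $f$, the convex cone of forms $A_1f(G)|_V$ misses the open cone of negative definite forms on $V$. A separating functional is $Y\mapsto\tr(YX)$ for some nonzero $X\ge0$ with range in $V$. This $X$ is incoming.
\end{proof}

This leads to the following definition.

\medskip
\noindent\textbf{Complete Kreiss Condition.}
\begin{enumerate}
\item[(K1)] For $\gamma>0$, $\ker B\cap E^S=\{0\}$.
\item[(K2)] For $\gamma=0$ and each $(\tau,\omega)\neq0$, there is $f\in\mathcal F$ satisfying \eqref{LMI}.
\end{enumerate}

\begin{remark}
By \eqref{taylor}, \eqref{LMI} is a linear matrix inequality in at most $n$ real unknowns. If the real eigenvalues are semisimple, it asks for weights $f_\kappa>0$ that make $\sum f_\kappa\Pi_\kappa^*A_1\Pi_\kappa$ negative definite on $\ker B\cap(E^S\oplus E^C)$. Strictly dissipative boundary conditions satisfy the CKC with $f=1$.
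\end{remark}

The classical condition involves only incoming matrices of rank one.

\begin{lemma}\label{limit}
Let $(p_\nu,\xi_\nu,\omega_\nu)\to(p,i\tau,\omega)$ with $\re\xi_\nu>0$. If $w_\nu$ lies in the stable subspace of the corresponding matrix $M_\nu$ and $w_\nu\to w$, then $ww^*$ is incoming.
\end{lemma}

\begin{proof}
The spectral projector of $M_\nu$ for the eigenvalues near the unstable eigenvalues of $iG$ annihilates $w_\nu$ and tends to $\Pi^U$. Thus $w\in E^S\oplus E^C$. For a real polynomial $g$, the vector $g(-iM_\nu)w_\nu$ is again stable, so the form $A_1$ is nonnegative on it. In the limit, $w^*A_1g(G)^2w\ge0$. Finally, every $f\in\mathcal F$ is a sum of two squares of real polynomials.
\end{proof}

\begin{prop}\label{rankone}
Let $\bar p$ satisfy {\rm(K1)}. Suppose that at no nonzero real frequency is there a nonzero $w\in\ker\bar B$ with $ww^*$ incoming. Then all $p$ near $\bar p$ satisfy the UKC with a common constant. In particular, this follows from the CKC.
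\end{prop}

\begin{proof}
Otherwise there are $p_\nu\to\bar p$, convergent frequencies in $\mathbb S$, and stable unit vectors $w_\nu\to w$ with $\bar Bw=0$. If the limit frequency has $\gamma>0$, this contradicts (K1). If it has $\gamma=0$, Lemma \ref{limit} contradicts the hypothesis.
\end{proof}

Our main result is the following.

\begin{theorem}\label{main}
For $\bar p\in\mathcal P$, the following statements are equivalent.
\begin{enumerate}
\item[\rm(a)] $\bar p$ satisfies the CKC.
\item[\rm(b)] There is $\delta>0$ such that \eqref{sys} is strongly well-posed for every Lipschitz $p$ with $\sup|p-\bar p|<\delta$.
\item[\rm(c)] There are $k$ and $\delta>0$ such that \eqref{KE} holds, with constants that may depend on $p$, whenever $p-\bar p\in C_c^\infty(\bar\Omega)$, $B=\bar B$ and $\|p-\bar p\|_{C^k}<\delta$.
\end{enumerate}
\end{theorem}

Clearly (b) implies (c). The other two implications are proved in the next two subsections.

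\subsection{Necessity of the condition}

We need two lemmas, whose proofs are in the Appendix. The first one removes the Jordan blocks.

\begin{lemma}\label{split}
Let $A$ and $AG$ be real symmetric, with $A$ invertible, and let $X$ be incoming for $(A,G)$. Arbitrarily close to $(A,G,X)$ there is a triple $(A',G',X')$ with the same properties, such that all real eigenvalues of $G'$ are semisimple.
\end{lemma}

The second one shows that a conservative source can absorb any periodic boundary signal whose mean flux is positive.

\begin{lemma}\label{trap}
Let $D=\diag(c_1,\dots,c_m)$ be real, invertible and indefinite. Let $h:\R\to\C^m$ be smooth and $2\pi$-periodic, with nowhere vanishing components and $\mean(h^*Dh)>0$. For every sufficiently small $\gamma>0$, there are a smooth function $u$ and a smooth real symmetric matrix $H$ on $\R\times[0,\infty)$ such that
\begin{equation}\label{amp}
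u_t+\gamma u+Du_x+iHu=0,\qquad u(t,0)=h(t).
\end{equation}
Moreover, $|u|$ is periodic in $t$, and for some $\beta>0$ and all $\alpha$,
\[
|\partial^\alpha H|\le C_\alpha(1+|t|),\qquad |\partial^\alpha u|\le C_\alpha(1+|t|)^{|\alpha|}e^{-\beta x}.
\]
\end{lemma}

Thus $e^{\gamma t/\epsilon}u(t/\epsilon,x/\epsilon)$ is a rapidly growing solution of a system with the stiff source $iH(t/\epsilon,x/\epsilon)/\epsilon$. It takes the place of the exponential solutions in \cite{Y,ZY}. To measure the failure of \eqref{KE}, set
\[
\mathcal Q(p,U,\gamma)=\frac{\gamma^{-1}\|\cL U\|_\gamma^2+\langle BU\rangle_\gamma^2}{\langle U\rangle_\gamma^2}.
\]

\begin{lemma}\label{quasi}
Suppose that $\bar p$ violates the CKC, and let $\delta>0$. There are $\gamma>0$, a compact set $K\subset\bar\Omega$, a constant $p'$ with $|p'-\bar p|<\delta$, smooth symmetric coefficients $p_\lambda$ with boundary matrix $\bar B$, and smooth functions $U_\lambda$ supported in $K$, such that
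\[
p_\lambda\to p'\ \text{ in } C^\infty_{\rm loc}(\bar\Omega)\ \text{ as }\lambda\to\infty,\qquad
\mathcal Q(p_\lambda,U_\lambda,\gamma)<\delta\ \text{ for large }\lambda .
\]
\end{lemma}

\begin{proof}
Fix a real $\phi\in C_c^\infty(\R^{d+1})$ with $\phi(0)=1$, and put $\phi_\ell=\phi(\cdot/\ell)$. If (K1) fails at $(\xi,\omega)$, take a nonzero $w\in\ker B\cap E^S$ and let $U=\phi_\ell e^{\xi t+i\omega\cdot y}e^{xM}w$. Then $\mathcal Q(\bar p,U,\re\xi)=O(\ell^{-2})$, and we can take $p_\lambda=p'=\bar p$.

Assume from now on that (K2) fails at $(\tau,\omega)$, with $\tau^2+|\omega|^2=1$.

\textbf{Step 1:} Lemma \ref{dual} gives a nonzero incoming $X$ with $BX=0$. Take $(A',G',X')$ from Lemma \ref{split} and put
\[
\Delta=A_1G-A'G',\qquad A_0'=A_0+\tau\Delta,\qquad A_1'=A',\qquad A_j'=A_j+\omega_j\Delta\quad(j\ge2).
\]
With $B$ unchanged, this defines $p'$. Its matrix $G$ at $(\tau,\omega)$ is $G'$. We can arrange that $p'\in\mathcal P$, $|p'-\bar p|<\delta$ and $\tr(BX'B^*)<\delta\tr X'$. From here on all matrices refer to $p'$, and we drop the primes.

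\textbf{Step 2:} Write $X=\sum_{l=1}^nw_lw_l^*$ and let $h(t)=\sum_le^{ilt}w_l$. Then $\mean(hh^*)=X$, so
\begin{equation}\label{hprop}
\Pi^Uh=0,\qquad \mean|Bh|^2<\delta\mean|h|^2 .
\end{equation}
For each real eigenvalue $\kappa$, choose a real matrix $V_\kappa$ whose columns form a basis of $\ker(G-\kappa)$, with $V_\kappa^TA_0V_\kappa=I$ and $D_\kappa:=V_\kappa^TA_1V_\kappa$ diagonal. Since $\kappa$ is semisimple, $D_\kappa$ is invertible. Also $\Pi_\kappa=V_\kappa L_\kappa$, where $L_\kappa$ is real, $L_\kappa V_\kappa=I$, and $L_\kappa V_{\kappa'}=0$ for $\kappa'\ne\kappa$. The function $h_\kappa=L_\kappa h$ satisfies
\[
\mean(h_\kappa^*D_\kappa h_\kappa)=\tr(A_1\Pi_\kappa X)\ge0 .
\]
We solve \eqref{amp} with the data $(D_\kappa,h_\kappa)$, using one small $\gamma$ for all $\kappa$.

If $D_\kappa<0$, then $h_\kappa=0$, and we take $u_\kappa=0$ and $H_\kappa=0$. If $D_\kappa>0$, we take $H_\kappa=0$ and $u_{\kappa,j}=h_{\kappa,j}(t-x/c_j)e^{-\gamma x/c_j}$.

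If $D_\kappa$ is indefinite, we first add to $h_\kappa$ a small term $e^{i(n+1)t}v$ with $v^*D_\kappa v>0$. This makes the mean flux positive. We then add a small constant vector so that no component vanishes, which is possible because a smooth curve has measure zero in $\C$. We change $h$ by $V_\kappa$ times these terms, keeping \eqref{hprop}. Lemma \ref{trap} now provides $u_\kappa$ and $H_\kappa$.

\textbf{Step 3:} Let $H=\sum_\kappa L_\kappa^TH_\kappa L_\kappa$, and let $p_\lambda$ be the coefficients of \eqref{pert}. By \eqref{amp}, the vector $F_\kappa=(\cL+\gamma A_0+iH)V_\kappa u_\kappa$ satisfies $V_\kappa^TF_\kappa=0$. It therefore lies in the range of the symmetric matrix $A_1(\kappa-G)$. Choose a smooth $v_\kappa(t,x)$ with $iA_1(\kappa-G)v_\kappa=-F_\kappa$, and define
\[
U_\lambda=\phi_\ell\,e^{\gamma t+i\lambda(\tau t+\omega\cdot y)}\Big\{\sum_\kappa e^{i\lambda\kappa x}\big(V_\kappa u_\kappa+\lambda^{-1}v_\kappa\big)+e^{i\lambda xG}\Pi^Sh(t)\Big\}.
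\]
Conjugation by $e^{\gamma t+i\lambda(\tau t+\kappa x+\omega\cdot y)}$ turns $\cL_\lambda$ into
\[
i\lambda A_1(\kappa-G)+(\cL+\gamma A_0+iH)+\lambda^{-1}H\big(\tau(\partial_t+\gamma)+\omega\cdot\partial_y\big).
\]
Hence, for each $\kappa$, the terms of order $\lambda$ and of order $1$ cancel, except those in which $\phi_\ell$ is differentiated. For the last term in braces, the order $\lambda$ cancels and the rest decays like $e^{-c\lambda x}$. Thus, on the support of $\phi_\ell$,
\[
e^{-\gamma t}|\cL_\lambda U_\lambda|\le C\ell^{-1}e^{-\beta x}+C_\ell\big(\lambda^{-1}+e^{-c\lambda x}\big),
\]
with $C$ and $\beta>0$ independent of $\ell$. So $\limsup_{\lambda\to\infty}\|\cL_\lambda U_\lambda\|_\gamma^2\le C\ell^{d-2}$.

At $x=0$ the expression in braces tends to $h(t)$. Hence $\langle U_\lambda\rangle_\gamma\to\langle\phi_\ell h\rangle$ and $\langle BU_\lambda\rangle_\gamma\to\langle\phi_\ell Bh\rangle$. As $\ell\to\infty$, we have $\ell^{-d}\langle\phi_\ell h\rangle^2\to\langle\phi\rangle^2\mean|h|^2$, and likewise for $Bh$. In view of \eqref{hprop}, it remains to fix $\ell$ large.
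\end{proof}

\begin{proof}[Proof that {\rm(c)} implies {\rm(a)} in Theorem \ref{main}]
Suppose that the CKC fails. The quotient $\mathcal Q$ is invariant under translations in $(t,y)$ and under the scaling
\[
(p,U,\gamma)\mapsto\big(p(\cdot/\epsilon),U(\cdot/\epsilon),\gamma/\epsilon\big).
\]
Choose functions $\chi_\nu\in C_c^\infty(\bar\Omega)$, $\nu\ge1$, with disjoint supports in a bounded set, each equal to $1$ near some boundary point.

For each $\nu$, apply Lemma \ref{quasi} with $\delta_\nu\le1/\nu$ so small that $\delta_\nu\|\chi_\nu\|_{C^\nu}<2^{-\nu}$. Scale and translate so that $K\subset\{\chi_\nu=1\}$ and $\gamma\ge\nu$. Then choose $\lambda$ so large that $\mathcal Q<\delta_\nu$ and that $q_\nu=\chi_\nu(p_\lambda-\bar p)$ satisfies $\|q_\nu\|_{C^\nu}<2^{-\nu}$.

Let $p=\bar p+\sum_{\nu\ge\nu_0}q_\nu$. Then $p-\bar p$ is smooth and compactly supported, and it tends to zero in every $C^k$ as $\nu_0\to\infty$. For each $\nu\ge\nu_0$, there are $U$ and $\gamma\ge\nu$ with $\mathcal Q(p,U,\gamma)<1/\nu$. So \eqref{KE} fails for $p$, whatever $C$ and $\gamma_0$ are.
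\end{proof}

\subsection{Sufficiency of the condition}

The implication from (a) to (b) is the case $\mathcal K=\{\bar p\}$ of the next theorem.

\begin{theorem}\label{suff}
Let $\mathcal K\subset\mathcal P$ be compact, and let each of its points satisfy the CKC. Then $\mathcal K$ has a neighborhood $\mathcal N$ such that \eqref{sys} is strongly well-posed for every Lipschitz $p:\bar\Omega\to\mathcal N$.
\end{theorem}

By a \emph{symmetrizer} for $(M,\ker B)$ on an open subset of $\mathcal P\times\mathbb S$, we mean a smooth Hermitian matrix $R$ for which there are smooth rectangular matrices $N_1,N_2$ with
\begin{equation}\label{symm}
\re(RM)=\gamma N_1^*N_1+N_2^*N_2,\qquad N_1^*N_1+N_2^*N_2>0,\qquad R>0\ \text{ on }\ker B .
\end{equation}

\begin{lemma}\label{local}
Consider a point of $\mathcal P\times\mathbb S$ at which {\rm(K1)} holds if $\gamma>0$, and {\rm(K2)} holds if $\gamma=0$. Near this point, both $(M,\ker B)$ and $(-M^*,(\ker B)^\perp)$ have symmetrizers.
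\end{lemma}

We first deduce the theorem. This part follows the standard route \cite{BS,Me2}.

\begin{proof}[Proof of Theorem \ref{suff}]
\textbf{Step 1:} Patch finitely many local symmetrizers as $R=\sum\chi_l^2R_l$, where $\sum\chi_l^2=1$ on $\mathcal N\times\mathbb S$ and $\mathcal N\subset\mathcal P$ is a compact neighborhood of $\mathcal K$. Form $N_j$ by stacking the matrices $\chi_lN_{j,l}$. Extend $R$ and $N_j$ homogeneously with degree zero. With $\Lambda=|(\xi,\omega)|$, compactness gives
\[
\re(RM)=\gamma N_1^*N_1+\Lambda N_2^*N_2,\qquad N_1^*N_1+N_2^*N_2\ge c,\qquad R+CB^*B\ge c .
\]

Substitute $p=p(t,x,y)$. We use the paradifferential calculus in $(t,y)$ with parameter $\gamma\ge1$, see \cite[Appendix C]{BS} or \cite{Me2}. It applies to symbols that are smooth and homogeneous in $(\xi,\omega)$, and bounded and Lipschitz in $(t,y)$. Uniformly in $\gamma$, it has the following properties.
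\begin{itemize}
\item If $a,a'$ have degrees $m,m'$, then $\Op(a)$, $\Op(a)^*-\Op(a^*)$ and $\Op(a)\Op(a')-\Op(aa')$ have orders $m$, $m-1$ and $m+m'-1$. The first assertion needs only boundedness in $(t,y)$.
\item If $a$ has degree zero and $\re a\ge c$, then $\re\Op(a)\ge c/2$ for large $\gamma$.
\item If $a=a(t,y)$, then $\gamma(a-\Op(a))$ and $(a-\Op(a))\partial_{t,y}$ are bounded on $L^2$.
\end{itemize}

For $W=e^{-\gamma t}U$, the problem becomes $W_x-\mathcal MW=\tilde F$, $BW|_{x=0}=\tilde b$, where
\[
\mathcal M=-A_1^{-1}\Big(A_0(\partial_t+\gamma)+\sum_{j\ge2}A_j\partial_{y_j}\Big),\qquad \tilde F=e^{-\gamma t}A_1^{-1}F,\qquad \tilde b=e^{-\gamma t}b.
\]
The operator $\mathcal M-\Op(M)$ is uniformly bounded. Put $\mathcal R=\re\Op(R)$ and integrate $\frac d{dx}(\mathcal RW,W)$ over $x>0$. For $W\in H^1(\Omega)$ this gives
\[
(\mathcal RW,W)_{x=0}+2\gamma\|\Op(N_1)W\|^2+2\|\Lambda^{1/2}\Op(N_2)W\|^2\le C\|W\|\big(\|W\|+\|\tilde F\|\big).
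\]
Since $\Lambda\ge\gamma$, for large $\gamma$ the left side is at least $c'(\gamma\|W\|^2+\langle W\rangle^2)-C\langle BW\rangle^2$. This proves \eqref{KE} for $e^{-\gamma t}U\in H^1(\Omega)$.

\textbf{Step 2:} The same argument with the second symmetrizer shows that
\[
\gamma\|V\|^2+\langle V\rangle^2\le C\gamma^{-1}\|V_x+\mathcal M^*V\|^2
\]
for $V\in H^1(\Omega)$ with $V|_{x=0}\perp\ker B$. So, for $\tilde F,\tilde b\in L^2$, the functional
\[
-V_x-\mathcal M^*V\ \longmapsto\ (\tilde F,V)+\big(\tilde b,(BB^*)^{-1}BV\big)_{x=0}
\]
is well defined and bounded. A vector $W\in L^2(\Omega)$ that represents it is a weak solution.

For any weak $L^2$ solution, the mollifications in $(t,y)$ belong to $H^1$. By Friedrichs' commutator lemma, their data converge in $L^2$ to $(\tilde F,\tilde b)$. Hence the solution has an $L^2$ trace, satisfies \eqref{KE}, and is unique.

Suppose that the data vanish for $t<0$. Apply \eqref{KE} to $e^{\min(k,-t)}U$, absorb the commutator by taking $\gamma$ large, and let $k\to\infty$. We get $\|U\|_{\gamma+1}<\infty$. By iteration and \eqref{KE}, the norms $\|U\|_{\gamma+j}$ are bounded in $j$. Thus $U=0$ for $t<0$. The same holds with any other initial time.

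\textbf{Step 3:} As in \cite{GKO,ZY}, write $U=U_1+U_2$. Here $U_1$ solves $\cL U_1=F$ and $U_1|_{t=0}=U_0$, and its boundary component in the positive eigenspace of $A_1$ is zero. This problem is maximal and strictly dissipative. By the classical theory \cite[Chapter 9]{BS}, $U_1$ exists and obeys \eqref{SG}.

Let $U_2$ be the solution from Step 2 with zero source and with boundary data $b-BU_1$, extended by zero outside $[0,T]$. It vanishes for $t<0$, and \eqref{KE} bounds its trace. The energy identity, applied to its mollifications, shows that $U_2\in C([0,T];L^2)$ and gives \eqref{SG}.

For uniqueness, extend a solution with zero data by zero to $t<0$, cut it off near $t=T$, and apply the last assertion of Step 2.
\end{proof}

It remains to construct the local symmetrizers. The point is that a polynomial in $M$ maps solutions of $\hat U_x=M\hat U$ to solutions. The energy identity therefore applies to the image, and the eigenvalues near the imaginary axis never have to be separated.

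\begin{proof}[Proof of Lemma \ref{local}]
Continue the projectors $\Pi^S,\Pi^C,\Pi^U$ of the given point to a neighborhood by Cauchy integrals. They are smooth and commute with $M$. By Lyapunov's theorem and continuity, there are constant matrices $P^U,P^S>0$ such that $\re(P^UM)>0$ on the range of $\Pi^U$ and $\re(P^SM)<0$ on the range of $\Pi^S$.

If $\gamma>0$ at the given point, then $\Pi^C=0$ and we set $Z=0$. If $\gamma=0$, take $f$ from (K2). Choose a real polynomial $g$ such that $g^2-f$ vanishes to order $n$ at each real eigenvalue of $G$, and set $Z=g(-iM)\Pi^C$. Define
\begin{equation}\label{Rdef}
R=-Z^*A_1Z+K\,\Pi^{U*}P^U\Pi^U-\delta\,\Pi^{S*}P^S\Pi^S,\qquad K,\delta>0 .
\end{equation}
Since $Z$ commutes with $M$, \eqref{energy} gives, in the whole neighborhood,
\[
\re(RM)=\gamma Z^*A_0Z+K\,\Pi^{U*}\Sigma^U\Pi^U+\delta\,\Pi^{S*}\Sigma^S\Pi^S .
\]
Here $\Sigma^U=\Pi^{U*}\re(P^UM)\Pi^U+(I-\Pi^U)^*(I-\Pi^U)$ is smooth and positive definite. The matrix $\Sigma^S$ is defined in the same way from $\Pi^S$ and $-\re(P^SM)$. Take $N_1=A_0^{1/2}Z$, and form $N_2$ by stacking $(K\Sigma^U)^{1/2}\Pi^U$ and $(\delta\Sigma^S)^{1/2}\Pi^S$. Because $g$ does not vanish at the real eigenvalues, $N_1$ and $N_2$ have no common kernel.

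At the given point, $-Z^*A_1Z$ is positive definite on $\ker B\cap\ker\Pi^U$. For $\gamma>0$ this space is trivial. For $\gamma=0$ the claim is \eqref{LMI}, since $Z^*A_1Z=A_1f(G)\Pi^C$. Taking first $K$ large and then $\delta$ small, we get $R>0$ on $\ker B$. This persists nearby, so \eqref{symm} holds.

At the given point, the form $R$ is block diagonal with respect to $E^S\oplus E^C\oplus E^U$, and each block is nondegenerate. So $R$ is invertible, with constant signature, in a small connected neighborhood. Where $\gamma>0$ we have $\re(RM)>0$, so $R$ is negative definite on the $n^+$-dimensional stable subspace of $M$. Since $\dim\ker B=n-n^+$, it follows that $R$ is negative definite on the $R$-orthogonal complement of $\ker B$ throughout the neighborhood. In other words, $-R^{-1}>0$ on $(\ker B)^\perp$. Finally,
\[
\re\big((-R^{-1})(-M^*)\big)=R^{-1}\re(RM)R^{-1}.
\]
Thus $-R^{-1}$ is the second symmetrizer, with $N_jR^{-1}$ in place of $N_j$.
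\end{proof}

\section{Comparison with the Uniform Kreiss Condition}\label{sec3}

\subsection{The sign condition}

Following \cite{RR}, we say that $(A_1,G)$ satisfies the \emph{sign condition} if, for each real eigenvalue, all blocks of even size have one sign and all blocks of odd size have one sign. The two signs may differ, and they may depend on the eigenvalue.

This holds for strictly hyperbolic systems, which have one block for each real eigenvalue. It holds when $A_1$ is definite on each real eigenspace, which is the totally nonglancing case. It also allows glancing crossings, for example a block of size two together with a block of size one. It concerns the frozen coefficients only, and places no restriction on how the eigenvalues split nearby.

\begin{theorem}\label{signthm}
Suppose that $\bar p$ satisfies the sign condition at every nonzero real frequency. Then the statements of Theorem \ref{main} are equivalent to the UKC for $\bar p$.
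\end{theorem}

\begin{lemma}\label{signlem}
At a real frequency where the sign condition holds, the ranges of all incoming matrices lie in one subspace $E^+$ of dimension $n^+$. Moreover, $E^+$ is the limit of $E^S$ as this frequency is approached from $\gamma>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{signthm}]
The CKC implies the UKC by Proposition \ref{rankone}. Conversely, the UKC gives (K1). By Lemma \ref{signlem}, it also gives $\ker B\cap E^+=\{0\}$. So (K2) follows from Lemma \ref{dual}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{signlem}]
Let $X=\sum w_lw_l^*$ be incoming, and fix a real eigenvalue $\kappa$. For a block $\beta$ of size $m_\beta$ and sign $\varepsilon_\beta$, let $o_\beta\le m_\beta$ be the largest integer such that $z^{o_\beta}$ divides the $\beta$-components of all the $w_l$. Let $a_{l\beta}$ be their coefficients of $z^{o_\beta}$, and put $j=\max_\beta(m_\beta-1-2o_\beta)$. If $j\ge0$, then
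\[
\tr\big(A_1(G-\kappa)^j\Pi_\kappa X\big)=\sum_{\beta:\ m_\beta-1-2o_\beta=j}\varepsilon_\beta\sum_l|a_{l\beta}|^2 .
\]
The blocks in this sum have sizes of the same parity, and hence the same sign. So the sum is not zero. By \eqref{moments}, $j=0$ and the sign is positive.

Thus $2o_\beta\ge m_\beta-1$ for all blocks, with equality only if $\varepsilon_\beta=1$. The $\beta$-components therefore lie in a subspace independent of $X$. Its dimension is $m_\beta/2$ for even $m_\beta$, and $(m_\beta+\varepsilon_\beta)/2$ for odd $m_\beta$. This is the number of positive squares of $A_1$ on the block.

On $E^S\oplus E^U$, the form $A_1$ is nondegenerate and vanishes on both summands, so it has $\dim E^S$ positive squares. Hence the sum $E^+$ of $E^S$ and the above subspaces has dimension $n^+$. By Lemma \ref{limit}, every limit point of the stable subspaces is contained in $E^+$, and so equals it.
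\end{proof}

\subsection{Symmetrizers for elasticity}

Consider the system $u_{tt}=\sum_{j,k=1}^dC_{jk}\partial_j\partial_ku$ in dimension $d\ge2$. Here $u$ has $d$ components, $\partial_1=\partial_x$, and $C_{jk}=C_{kj}^T$ are real matrices. The isotropic tensor $\bar C$ is given by
\[
\sum_{j,k}z_j^*\bar C_{jk}z_k=\lambda_0|\tr \mathbf z|^2+\frac{\mu_0}2|\mathbf z+\mathbf z^T|^2,\qquad \mu_0>0,\quad d\lambda_0+2\mu_0>0,
\]
where $\mathbf z$ is the matrix with columns $z_j$. For $d\ge3$ the shear speed is multiple. It splits under anisotropic perturbations, also at glancing points.

After the Laplace--Fourier transform, put $z_1=\hat u_x$, $z_j=i\omega_j\hat u$ for $j\ge2$, and $\sigma_j=\sum_kC_{jk}z_k$. Then $V=(\hat u,\sigma_1)$ solves a system $V_x=M(C,\xi,\omega)V$, where $M$ is smooth for $C$ near $\bar C$.

\begin{theorem}\label{elast}
Let $(\xi_0,\omega_0)\in\mathbb S$, and let $B$ be a $d\times2d$ matrix. Suppose that $|Bw|\ge c|w|$ on the stable subspace of $M(\bar C,\xi,\omega)$ for all $(\xi,\omega)$ near $(\xi_0,\omega_0)$ with $\gamma>0$. Then $(M,\ker B)$ has a symmetrizer \eqref{symm}, smooth in $(C,\xi,\omega)$, on a full neighborhood of $(\bar C,\xi_0,\omega_0)$.
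\end{theorem}

\begin{proof}
Define Hermitian matrices, depending smoothly on $(C,\xi,\omega)$, by
\[
V^*A_1V=-2\re(\bar\xi\,\hat u^*\sigma_1),\qquad V^*A_0V=|\xi|^2|\hat u|^2+\sum_{j,k}z_j^*C_{jk}z_k .
\]
The equation gives $(\hat u^*\sigma_1)_x=\xi^2|\hat u|^2+\sum z_j^*C_{jk}z_k$. Hence \eqref{energy} holds for all complex $\xi$.

If $\re\xi_0>0$, this identity excludes imaginary eigenvalues of $M$. If $\xi_0=0$, ellipticity does. In both cases \eqref{Rdef} with $Z=0$ is a symmetrizer.

Let $\xi_0=i\tau_0\ne0$. Near this point, $A_0>0$ and $A_1$ is invertible with $d$ positive eigenvalues. The proofs of Lemmas \ref{dual}, \ref{limit}, \ref{local} and \ref{signlem} use only these properties, smoothness and \eqref{energy}. So it suffices to check the sign condition for $G=-iM(\bar C,i\tau_0,\omega_0)$.

A real eigenvalue $\kappa$ satisfies $\tau_0^2=s^2(\kappa^2+|\omega_0|^2)$ for exactly one of $s^2=\mu_0$ and $s^2=\lambda_0+2\mu_0$. The corresponding $\hat u$ is orthogonal or parallel to $(\kappa,\omega_0)$, respectively. Hence every eigenvector $r$ extends to an analytic family $r(z)$ with $r(\kappa)=r$ and
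\[
M(\bar C,i\tau(z),\omega_0)\,r(z)=iz\,r(z),\qquad \tau(z)^2=s^2(z^2+|\omega_0|^2),\quad\tau(\kappa)=\tau_0 .
\]
By \eqref{energy}, $\im z\cdot r^*A_1r=-\im\tau(z)\cdot r^*A_0r$. Letting $\im z\to0$, we get
\begin{equation}\label{group}
r(z)^*A_1r(z)=-\tau'(z)\,r(z)^*A_0r(z)\qquad\text{for real } z .
\end{equation}
If $\kappa\ne0$, then $\tau'(\kappa)\ne0$ and $A_1$ is definite on the eigenspace. All blocks then have size one and the same sign.

If $\kappa=0$, then $\tau'(0)=0$ and $\tau''(0)\neq0$. Differentiating the eigenvalue equation and \eqref{group} at $z=0$ gives
\[
Gr'=r,\qquad 2\,r'^*A_1r=-\tau''(0)\,r^*A_0r .
\]
The first relation excludes blocks of size one. If $r$ were in the range of $G^2$, then $G^2r'=0$ would give $r'^*A_1r=0$. So the second relation excludes blocks of size three or more. It also shows that every block has the sign of $-\tau''(0)$.
\end{proof}

\subsection{An ill-posed problem}

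Write $\Omega_T=\Omega\cap\{t<T\}$.

\begin{theorem}\label{example}
For $d=2$ and $n=12$, there is $\bar p\in\mathcal P$ with the following properties.
\begin{enumerate}
\item[\rm(a)] All constant $p$ in a neighborhood of $\bar p$ satisfy the UKC with a common constant.
\item[\rm(b)] There are smooth symmetric perturbations of $\bar A_2$, with bounded derivatives and arbitrarily small in any given $C^k$, for which no choice of $s,T,C>0$ makes
\[
\|U\|_{L^2(\Omega_{T'})}\le C\|\cL U\|_{H^s(\Omega_{T'})}
\]
true for all $T'\le T$ and all $U\in C_c^\infty(\bar\Omega)$ with $U=0$ for $t\le0$ and $BU|_{x=0}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Theta$ be the $6\times3$ matrix whose rows are $(e_i\pm e_j)^T/2$, $1\le i<j\le3$. Then $\Theta^T\Theta=I_3$, and each row has squared length $1/2$. Let $S$ be the cyclic shift on $\C^6$ and let $\Gamma=S\Theta\Theta^T$, so that $|\Gamma_{kl}|\le1/2$. For a constant $a\in(1,2)$ close to $1$, let $\bar p$ be the problem
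\[
\partial_tU_k^\pm\pm(\partial_x+2^k\partial_y)U_k^\pm=0\quad(1\le k\le6),\qquad U^+=a\Gamma U^-\ \text{ at } x=0 .
\]

\textbf{Step 1:} We prove (a) with Proposition \ref{rankone}. For $\gamma>0$ we have $E^S=\{w^-=0\}$, so (K1) holds. The matrix $G$ is diagonal, with entries $\kappa_k^\pm=\mp\tau-2^k\omega$. Thus $\kappa_k^+=\kappa_l^-$ if and only if $2\tau=(2^l-2^k)\omega$. Let $w\in\ker B$ with $ww^*$ incoming. We show that $w^-=0$, and hence $w=0$.

Suppose that $\tau\ne0$. The nonzero numbers $2^l-2^k$ are distinct, so there is at most one coincidence $\kappa_k^+=\kappa_l^-$. If there is none, \eqref{moments} gives $w^-=0$. If there is one, then $\omega\ne0$ and only $w_l^-$ can be nonzero among the components of $w^-$. But $|w_l^-|\le|w_k^+|\le\frac a2|w_l^-|$, so $w^-=0$ again.

Suppose that $\tau=0$. Then \eqref{moments} says that $v=w^-$ satisfies
\begin{equation}\label{six}
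a|(\Gamma v)_k|\ge|v_k|,\qquad 1\le k\le6 .
\end{equation}
Consider first $a=1$. Since $|\Gamma v|=|\Theta^Tv|\le|v|$, all six inequalities are equalities, and $v=\Theta z$ for some $z\in\C^3$. Then $\Gamma v=Sv$, so the six numbers $|z_i\pm z_j|$ are equal. This means that $z_1,z_2,z_3$ are mutually orthogonal vectors of equal length in $\C=\R^2$. Hence $z=0$. By compactness of the unit sphere, \eqref{six} has no nonzero solution for $a$ close to $1$ either. We fix such an $a>1$, and (a) follows.

\textbf{Step 2:} Although \eqref{six} has no nonzero solution, its squared form can hold on average. Let
\[
z(t)=(e^{it},e^{2it},e^{3it})^T+z_0,\qquad h^-=\Theta z,\qquad h^+=aS\Theta z .
\]
Then $h^+=a\Gamma h^-$. For $z_0=0$, we have $\mean(|h_k^+|^2-|h_k^-|^2)=(a^2-1)/2>0$ for each $k$. Choose $z_0$ small so that these means stay positive and no $h_k^\pm$ vanishes. Apply Lemma \ref{trap} with $D=\diag(1,-1)$ to each pair $(h_k^+,h_k^-)$, using the same $\gamma$. We obtain $u_k$ and $H_k$, and we put $H=\diag(H_1,\dots,H_6)$.

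Let $t_\nu=2^{-\nu}$, $\epsilon_\nu=4^{-\nu}$ and $\lambda_\nu=2^{\nu^2}$. Take $\chi\in C_c^\infty((0.9,1.7))$ equal to $1$ on $[1,1.5]$, and define
\[
A_2(t,x)=\bar A_2+\sum_{\nu\ge\nu_0}\frac{\chi(t/t_\nu)}{\lambda_\nu\epsilon_\nu}\,H\Big(\frac{t-t_\nu}{\epsilon_\nu},\frac x{\epsilon_\nu}\Big).
\]
The terms have disjoint supports, and their $C^m$ norms are $O(\lambda_\nu^{-1}\epsilon_\nu^{-m-2})$. So the sum is smooth, and it tends to zero in every $C^m$ as $\nu_0\to\infty$. By \eqref{amp}, the function with components
\[
U_k^\nu=e^{i\lambda_\nu(y-2^kx)}\,e^{\gamma(t-t_\nu)/\epsilon_\nu}\,u_k\Big(\frac{t-t_\nu}{\epsilon_\nu},\frac x{\epsilon_\nu}\Big)
\]
solves $\cL U^\nu=0$ and $BU^\nu|_{x=0}=0$ exactly for $t_\nu\le t\le T':=\frac32t_\nu$.

\textbf{Step 3:} Let $\theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\phi\in C_c^\infty(\R)$ equal $1$ near $0$. Set
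\[
U=\theta\big((t-t_\nu)/\epsilon_\nu\big)\,\phi(x/\ell)\,\phi(y/\ell)\,U^\nu ,
\]
and cut it off after time $T'$. Divide the proposed inequality by $\ell^{1/2}$ and let $\ell\to\infty$.

On the right, only the term containing $\theta'$ survives. It is supported in $0\le t-t_\nu\le\epsilon_\nu$, and it contributes $O(\lambda_\nu^{s+1})$. Since each $|u_k|$ is periodic in time, the limit of the left side is at least $c\,\epsilon_\nu\exp(\gamma2^{\nu-1})$. Letting $\nu\to\infty$ gives a contradiction.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{split}}

For a real eigenvalue $\kappa$, let $m_\kappa$ be the largest size of its blocks. By induction, it suffices to lower $\sum_\kappa(m_\kappa-1)$ by an arbitrarily small perturbation. Take $\kappa$ with $m=m_\kappa\ge2$. Replacing $G$ by $G-\kappa$, we may assume that $\kappa=0$. Let $E$ be the range of $\Pi=\Pi_0$.

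We change the pair only on the blocks of $E$. A block $\mathcal V_{z^k}$ is replaced by $\mathcal V_q$ with $q$ close to $z^k$, keeping its sign and its orthogonality to the other summands. This gives real pairs $(A_\epsilon,G_\epsilon)\to(A,G)$ as $\epsilon\downarrow0$, with $A_\epsilon$ and $A_\epsilon G_\epsilon$ symmetric.

\textbf{Case 1: the blocks of size $m$ all have the same sign.}
Write $X=\sum w_lw_l^*$. Up to sign, $\tr(AG^{m-1}\Pi X)$ is the sum of $|a(0)|^2$ over the components $a$ of the $w_l$ in these blocks. It vanishes by \eqref{moments}. So each such component has the form $a=za_1$ with $\deg a_1\le m-2$.

On the blocks of size $m$, take $q=(z^2+\epsilon^2)z^{m-2}$ and replace $a$ by $a_\epsilon=(z+i\epsilon)a_1$. Leave all other components unchanged. This defines vectors $w_{l,\epsilon}$ and matrices $X_\epsilon=\sum w_{l,\epsilon}w_{l,\epsilon}^*\to X$.

The polynomial $a_\epsilon$ is annihilated by $(G_\epsilon-i\epsilon)G_\epsilon^{m-2}$. Hence it belongs to $E^S\oplus E^C$ for $iG_\epsilon$. Moreover, for every real polynomial $f$,
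\[
[f(G_\epsilon)a_\epsilon,a_\epsilon]_q=\frac1{2\pi i}\oint\frac{f\,a_1\bar a_1}{z^{m-2}}\,dz=[f(G)a,a]_{z^m}.
\]
Thus $\tr(A_\epsilon f(G_\epsilon)X_\epsilon)=\tr(Af(G)X)$, and $X_\epsilon$ is incoming. No block of size $m$ remains at $0$, and no new real eigenvalue has appeared.

\textbf{Case 2: the blocks of size $m$ have both signs.}
On each block of $E$, of size $k$ say, take $q=\prod_{j<k}(z-j\epsilon)$. Then $G_\epsilon|_E$ is diagonalizable, with eigenvalues $0,\epsilon,\dots,(m-1)\epsilon$. For small $\epsilon$ these differ from the other eigenvalues. Define
\[
\Phi_\epsilon(Y)=\big(\tr(A_\epsilon G_\epsilon^j\Pi Y)\big)_{0\le j<m}\in\R^m .
\]
By \eqref{moments}, $\Phi_0(X)=(\alpha,0,\dots,0)$ with $\alpha\ge0$.

We claim that $\Phi_0$ maps the cone $\mathcal C$ of matrices $Y\ge0$ with range in $E$ onto $\R^m$. Otherwise its image, a convex cone, lies in a closed half-space. There is then a nonzero real polynomial $f$ of degree less than $m$ with $Af(G)\ge0$ on $E$. Restricting to two blocks of size $m$ with opposite signs gives $[f(G)a,a]_{z^m}=0$ for all $a$. By polarization and nondegeneracy, $z^m$ divides $f$. This is a contradiction.

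Choose $Y_j^\pm\in\mathcal C$ with $\Phi_0(Y_j^\pm)=\pm e_j$. For small $\epsilon$, the convex hull of the vectors $\Phi_\epsilon(Y_j^\pm)$ contains a fixed ball about the origin. So there are $Y_\epsilon\in\mathcal C$ with $Y_\epsilon\to0$ and $\Phi_\epsilon(Y_\epsilon)=\Phi_0(X)-\Phi_\epsilon(X)$. For $X_\epsilon=X+Y_\epsilon$, we then have
\[
\tr\big(A_\epsilon f(G_\epsilon)\Pi X_\epsilon\big)=\alpha f(0)\qquad\text{whenever }\deg f<m .
\]
Taking for $f$ the Lagrange polynomials of the nodes $j\epsilon$ gives \eqref{moments} at the new eigenvalues. The conditions at the other eigenvalues and the space $E^S\oplus E^C$ are unchanged. Hence $X_\epsilon$ is incoming. \qed

\subsection{Proof of Lemma \ref{trap}}

We look for $u_j=\sqrt{\rho_j}\,e^{i\theta_j}$. We first choose intensities $\rho_j$ that conserve the total energy, and then read off $H$.

\textbf{Step 1:} The free intensities $r_j=|h_j(t-x/c_j)|^2e^{-2\gamma x/c_j}$ are positive and satisfy $(\partial_t+2\gamma+c_j\partial_x)r_j=0$. Put
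\[
r=\sum_jr_j,\qquad J=\sum_jc_jr_j,\qquad \psi(t,x)=\int_0^\infty e^{-2\gamma s}J(t-s,x)\,ds .
\]
These functions are periodic in $t$, and
\[
(\partial_t+2\gamma)\psi=J,\qquad \psi_x=-r .
\]
As $\gamma\to0$, the function $2\gamma\psi(t,0)$ tends uniformly to $\mean(h^*Dh)>0$. So, for each small $\gamma$, there are $x_*,K>0$ such that $K\psi\ge r$ for $0\le x\le2x_*$.

\textbf{Step 2:} Since $D$ is indefinite, there are $b_j>0$ with $\sum b_j=1$ and $\sum c_jb_j=0$. Choose a smooth $\sigma(x)$ with $0\le\sigma'\le1$, equal to $x$ for $x\le x_*$ and constant for $x\ge2x_*$. Let $\chi=e^{-K(x-\sigma)}$ and define
\[
\rho_j=\chi\big[r_j+b_j(1-\sigma')(K\psi-r)\big].
\]
In this step $r_j$, $r$, $J$ and $\psi$ are evaluated at $(t,\sigma(x))$. The bracket is positive, periodic in $t$, and independent of $x$ for $x\ge2x_*$. Furthermore,
\[
\sum_j\rho_j=\chi\big[\sigma'r+(1-\sigma')K\psi\big]=-\partial_x(\chi\psi),\qquad
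\sum_jc_j\rho_j=\chi J=(\partial_t+2\gamma)(\chi\psi).
\]
Hence the functions $s_j=(\partial_t+2\gamma+c_j\partial_x)\rho_j$ satisfy $\sum_js_j=0$. For $x\le x_*$ we have $\rho_j=r_j$, so each $s_j$ vanishes there.

\textbf{Step 3:} Let $\theta_1^\infty=\pi/2$ and $\theta_j^\infty=0$ for $j\ge2$. Take a smooth $\eta(x)$ with $\eta(0)=1$ and $\eta=0$ for $x\ge x_*$. Using a smooth branch of the argument, set
\[
\theta_j=\eta(x)\arg h_j(t)+(1-\eta(x))\theta_j^\infty .
\]
Define
\[
H_{jj}=-(\partial_t+c_j\partial_x)\theta_j,\qquad H_{1j}=H_{j1}=\frac{s_j}{2\sqrt{\rho_1\rho_j}}\quad(j\ge2),
\]
and let all other entries be zero. After multiplication by $\bar u_j$, the $j$th equation in \eqref{amp} reduces to
\[
\tfrac12s_j+i\sum_{l\ne j}H_{jl}\sqrt{\rho_j\rho_l}\,e^{i(\theta_l-\theta_j)}=0 .
\]
For $x\le x_*$, every term vanishes. For $x\ge x_*$, we have $e^{i(\theta_1-\theta_j)}=i$ when $j\ge2$. The equation then holds for $j\ge2$ by the choice of $H_{j1}$, and for $j=1$ because $\sum s_j=0$.

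Clearly $u(t,0)=h(t)$. The stated bounds follow from the form of $\rho_j$ and from the fact that $\arg h_j$ is the sum of a linear and a periodic function. \qed

\end{document}
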